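\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}

\title{Trace Realization in Thin Layers:\\
A Sixth-Power Lower Bound for Hilbert Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The second part of Hilbert's 16th problem concerns the Hilbert number $H(d)$,
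the supremum of the numbers of limit cycles of planar polynomial vector fields
of degree at most $d$. Its order of growth is unknown. The strongest lower
bound so far, due to Lundberg, has order $d^4$, which is also the order that
Gasull suggested as an upper bound.

We prove that $H(d)\geq\lfloor d/28\rfloor^6$ for every $d\geq56$, so the
suggested quartic bound is false. The limit cycles are hyperbolic and form a
single nest. The proof rests on a trace identity that expresses a rapidly
oscillating power of a nonreal root through the real roots of the same
equation. We realize the sum over the real roots as the first variation of a
return map, by letting each orbit cross a thin layer along the graph of a
rational function. Whether $H(d)$ is bounded by some power of $d$ remains open.
\end{abstract}

\section{Introduction}

For $P,Q\in\R[x,y]$, let $\pi(P,Q)$ be the number of limit cycles, that is, of
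isolated periodic orbits, of the system
\[
 \dot x=P(x,y),\qquad \dot y=Q(x,y).
\]
The Hilbert number of degree $d$ is
\begin{equation}\label{eq:def-H}
 H(d):=\sup\{\pi(P,Q):\deg P\leq d,\ \deg Q\leq d\}.
\end{equation}
Determining it is the second part of Hilbert's 16th problem~\cite{Hil02};
see \cite{Ily02,Gas24} for surveys. A recent manuscript~\cite{OAI26} claims
that $H(d)$ is finite for every $d$. Nothing below depends on that claim.
Smale's 13th problem~\cite{Sma98} asks whether $H(d)$ is bounded by a fixed
power of $d$.

Otrokov~\cite{Otr54} showed in 1954 that $H(d)=\Omega(d^2)$. In 1995,
Christopher and Lloyd~\cite{CL95} obtained $H(d)=\Omega(d^2\ln d)$ by repeated
replication of limit cycles. Later work, including that of Itenberg and
Shustin~\cite{IS00} and of Han and Li~\cite{HL12}, improved the constant in
this bound.

Qin and Sun~\cite{QS26} gained a second logarithm by perturbing a Chebyshev
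Hamiltonian on many period annuli at once. They proved
\[
 H(4\cdot3^r-5)\geq4r^2\cdot3^{2r-2}-(3^r-1)^2,\qquad r\geq2,
\]
and hence $H(d)=\Omega(d^2\ln^2d)$. Liu, Qin, and Sun~\cite{LQS26} then passed
the exponent two. Using compositions of power maps realized along a polycycle,
they showed that $H(d)=\Omega(d^{2.221004})$.

Most recently, Lundberg~\cite{Lun26} proved
\[
 H(12m)\geq m^4,\qquad m\geq2.
\]
This disproved Lloyd's conjecture that $H(d)=O(d^3)$~\cite{Llo88}. It also
reached the order $d^4$ that Gasull~\cite[p.~1348]{Gas24} had suggested as a
possible upper bound. Table~\ref{tab:orders} summarizes these results.

\begin{table}[htbp]
\centering
\caption{Orders of growth of lower bounds for $H(d)$.}
\label{tab:orders}
\begin{tabular}{ll}
\hline
Source & Order\\
\hline
Otrokov~\cite{Otr54} & $d^2$\\
Christopher and Lloyd~\cite{CL95} & $d^2\ln d$\\
Qin and Sun~\cite{QS26} & $d^2\ln^2d$\\
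Liu, Qin, and Sun~\cite{LQS26} & $d^{2.221004}$\\
Lundberg~\cite{Lun26} & $d^4$\\
Theorem~\ref{thm:main} & $d^6$\\
\hline
\end{tabular}
\end{table}

We raise the exponent from four to six.

\begin{theorem}[Main theorem]\label{thm:main}
For every integer $m\geq2$, some real planar polynomial vector field of degree
at most $28m$ has at least $m^6+3m^4$ nested hyperbolic limit cycles. In
particular,
\begin{equation}\label{eq:main}
 H(28m)\geq m^6+3m^4.
\end{equation}
\end{theorem}

Since $H$ is nondecreasing, this gives a bound in every large degree.

\begin{corollary}\label{cor:all-degrees}
For every integer $d\geq56$,
\[
 H(d)\geq\left\lfloor\frac d{28}\right\rfloor^6.
\]
Thus $H(d)$ is not $O(d^a)$ for any $a<6$.
\end{corollary}

The oscillation comes from an algebraic identity. Put $N=m^2$. We choose real
rational functions $R$ and $\gamma$ of degree $N+1$ with the same simple poles,
and we let $\gamma$ vanish to order $N+1$ at the origin. The sum of $\gamma^K$
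over the solutions of $R(t)=h$ is a polynomial $p(h)$ of degree at most $K$,
although $\gamma^K$ has degree $(N+1)K$. There are $N$ intervals of values of
$h$, called windows, in which exactly two solutions $\zeta(h),\bar\zeta(h)$ are
nonreal. In these windows,
\begin{equation}\label{eq:idea}
 \sum_{b\in\R,\ R(b)=h}\gamma(b)^K-p(h)=-2\re\gamma(\zeta(h))^K.
\end{equation}
In a typical window the right side has on the order of $NK$ sign changes.
Taking $K$ proportional to $N$ gives on the order of $N^3=m^6$ sign changes in
all.

The difficulty is to realize the left side of \eqref{eq:idea} with a vector
field of low degree. We start from the horizontal flow on a cylinder with
coordinates $(t,h)$, and alter it in a thin layer along the graph of $R$. An
orbit at height $h$ crosses this layer once for each real solution $b$. During
a crossing it slides along the graph towards an attracting point, receives a
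small push, and slides back. The return trip amplifies the push by a factor
that contains $\gamma(b)^K$. The sliding is governed by a logarithmic
derivative, so the exponent $K$ appears only in coefficients. A single layer
serves all the real solutions, and a second layer along a line subtracts $p$.
The resulting field has degree $O(N+K)$ in $t$ and bounded degree in $h$. A
shear then converts it into a planar field of degree $O(m)$.

The closest earlier work is Lundberg's~\cite{Lun26}, and three of its ideas are
used here. They are to evaluate a high power at a complex root of a pencil of
polynomials, to make that root swing by placing zeros at geometric scales, and
to lower the degree by the shear of Section~\ref{sec:shear}. Lundberg reaches
the complex root through a contour integral whose integrand contains the power,
and this limits the exponent to $O(N)$. Passing to the real roots allows
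exponents of order $N^2$. That large powers can be produced by conjugation at
no cost in degree is exploited in~\cite{LQS26}. De Maesschalck and
Torregrosa~\cite{DMT25} concentrated a perturbation near an algebraic curve by
a different mechanism. Identities in which a few high powers add up to a
polynomial of low degree also occur in Waring's problem for
polynomials~\cite{NS79}.

Section~\ref{sec:realization} proves a general realization theorem on the
cylinder. Sections~\ref{sec:pencil} and~\ref{sec:oscillation} construct the
rational functions and count the sign changes. Section~\ref{sec:shear} passes
from the cylinder to the plane. Section~\ref{sec:main-proof} proves
Theorem~\ref{thm:main} and Corollary~\ref{cor:all-degrees}. No computer
calculation is used.

\section{A trace realization theorem}\label{sec:realization}

We work in two stages. First we show that certain orbits with jumps are limits
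of orbits of rational vector fields. Then we choose the jumps so that they add
up to a prescribed sum over real roots.

Let $\cZ=(\R/2\pi\Z)\times\R$ have coordinates $(\theta,h)$. A vector field
$E\,\partial_\theta+F\,\partial_h$ has \emph{type $(n,e)$} if $E$ and $F$ are
real trigonometric polynomials of degree at most $n$ in $\theta$ whose
coefficients are polynomials of degree at most $e$ in $h$. A periodic orbit is
\emph{essential} if it winds once around $\cZ$. The substitution
$t=\tan(\theta/2)$ identifies the complement of the line $\theta=\pi$ with the
$(t,h)$-plane, and $\partial_\theta=\frac12(1+t^2)\partial_t$.

Throughout this section, $A$ and $B$ are coprime monic real polynomials of
degrees $N+1$ and $N$, where $N\geq1$. Put
\[
 R=A/B,\qquad W=A'B-AB'.
\]
Set $(A_1,B_1)=(A,B)$ and $(A_2,B_2)=(t,-1)$. For $i=1,2$, define
\[
 R_i=A_i/B_i,\qquad \Sigma_i(t,h)=A_i(t)-hB_i(t),\qquad
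 \cC_i=\{\Sigma_i=0\}.
\]
Thus $\cC_1$ is the graph of $R$ and $\cC_2$ is the line $h=-t$. We write
$\Sigma_i'$ for $\partial\Sigma_i/\partial t$. On $\cC_i$ we have
$\Sigma_i'=B_iR_i'$.

\subsection{Broken orbits and thin layers}

Given real rational functions $a_1,a_2,a_3$ of $t$, define
\[
 g_1(s,t)=\frac{s\,a_1(t)+a_2(t)}{(1+s^2)^2},\qquad
 g_2(s,t)=\frac{a_3(t)}{1+s^2}.
\]
The \emph{layer equation} of $\cC_i$ is
\begin{equation}\label{eq:layer}
 \frac{dt}{ds}=B_i(t)\,g_i(s,t),\qquad s\in\R.
\end{equation}
With $s=\tan\psi$ it becomes an equation on $|\psi|\leq\pi/2$ that is smooth
away from the poles of $g_i$. Its solutions may therefore be prescribed at
$s=\pm\infty$, and they depend smoothly on the data.

Let $(b,h)\in\cC_i$, and suppose that $\sigma=\sgn\Sigma_i'(b,h)$ is nonzero.
The \emph{passage} at this point is the solution of \eqref{eq:layer} that tends
to $b$ as $\sigma s\to-\infty$. We call it \emph{regular} if it exists for all
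$s$ and the closure of its range lies in the interior of a compact interval $I$
such that
\begin{itemize}
\item $B_i$ and $R_i'$ have no zero on $I$, and $g_i$ has no pole there;
\item the graph of $R_i$ over $I$ does not meet the other curve.
\end{itemize}
A regular passage has a limit $b^+$ as $\sigma s\to+\infty$.

The \emph{broken orbit} from $h$ starts at $t=-\infty$ at height $h$ and moves
horizontally to the right. When it meets $\cC_i$ at a point with abscissa $b$,
it jumps to $(b^+,R_i(b^+))$ and resumes its horizontal motion. It is
\emph{regular} if it reaches $t=+\infty$ after finitely many passages, all of
them regular. Its final height is then denoted by $\Pi(h)$.

Each horizontal piece of a regular broken orbit meets the curves only at its
ends, and does so transversally. Hence regularity persists, and $\Pi(h)$ varies
continuously, under small changes of $h$ and under changes of $g_i$ caused by
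$C^1$-small changes of the $a_j$ on the intervals $I$ that occur. If the $a_j$
depend smoothly on a parameter, then so does $\Pi(h)$.

Now assume that
\begin{equation}\label{eq:growth}
 \begin{gathered}
 a_1,a_2,a_3\text{ have no real poles,}\\
 a_1=O(1),\quad a_2=O(|t|^N),\quad a_3=O(1)\qquad(|t|\to\infty).
 \end{gathered}
\end{equation}
For $0<\eta\leq1$, define
\begin{equation}\label{eq:field}
 Y_i=\frac1\eta\,g_i\!\left(\frac{\Sigma_i}\eta,t\right)\Sigma_i'\,
 \bigl(B_i\,\partial_t+\Sigma_i'\,\partial_h\bigr),\qquad
 V_\eta=\frac{1+t^2}2\bigl(\partial_t+Y_1+Y_2\bigr).
\end{equation}
The field $Y_i$ annihilates $\Sigma_i$, and
\begin{equation}\label{eq:profiles}
 \frac1\eta\,g_1\!\left(\frac{\Sigma_1}\eta,t\right)
 =\frac{\eta^2(\Sigma_1a_1+\eta a_2)}{(\eta^2+\Sigma_1^2)^2},\qquad
 \frac1\eta\,g_2\!\left(\frac{\Sigma_2}\eta,t\right)
 =\frac{\eta\,a_3}{\eta^2+\Sigma_2^2}.
\end{equation}
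On a compact subset of $\cZ\setminus(\cC_1\cup\cC_2)$ we have
$|\Sigma_1|\geq c(1+|t|)^{N+1}$ and $|\Sigma_2|\geq c(1+|t|)$ for some $c>0$.
By \eqref{eq:growth} and \eqref{eq:profiles}, the components of $Y_1$ and $Y_2$
in the basis $\partial_t,\partial_h$ are
\begin{equation}\label{eq:decay}
 O\bigl(\eta/(1+t^2)\bigr)
\end{equation}
on such a set. It follows that the rational field $V_\eta$ extends analytically
across $\theta=\pi$. Moreover, $V_\eta\to\partial_\theta$ uniformly on compact
subsets of $\cZ\setminus(\cC_1\cup\cC_2)$ as $\eta\to0$.

\begin{lemma}[Thin layers]\label{lem:layers}
Assume \eqref{eq:growth}. Let $\cJ\subset\R$ be compact, and suppose that the
broken orbit from each $h\in\cJ$ is regular. For all small $\eta$, the orbit of
$V_\eta$ through each point $(\pi,h)$ with $h\in\cJ$ winds once around $\cZ$
and first returns to the line $\theta=\pi$, transversally, at a height
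$\Pi_\eta(h)$. For every $h\in\cJ$, we have $\Pi_\eta(h)\to\Pi(h)$ as
$\eta\to0$.
\end{lemma}

\begin{proof}
By compactness it suffices to take sequences $\eta\to0$ and $h_\eta\to h\in\cJ$,
and to show that $\Pi_\eta(h_\eta)$ is eventually defined and tends to
$\Pi(h)$. We follow the true orbit along the broken orbit from $h$. Constants
are independent of $\eta$ and of the small number $\varrho$ introduced below.

Consider one passage $t_*(s)$, on the curve $\cC_i$, with data $b,b^+,\sigma,I$.
Since $B_i\neq0$ on $I$, the functions $t$ and $\Sigma_i$ are coordinates on
$I\times\R$. Choose $\varrho_0>0$ so that the box
$\{t\in I,\ |\Sigma_i|\leq\varrho_0\}$ misses the other curve and
$\sigma\Sigma_i'>0$ on it. In this box the other layer field is $O(\eta)$.
Along $\partial_t+Y_1+Y_2$ we therefore have
\[
 \dot\Sigma_i=\Sigma_i'+O(\eta),\qquad
 \dot t=1+O(\eta)+\eta^{-1}B_i\,g_i(\Sigma_i/\eta,t)\,\Sigma_i'.
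\]
So $s=\Sigma_i/\eta$ can serve as the independent variable. Since $g_i$ is
bounded on $\R\times I$,
\begin{equation}\label{eq:inner}
 \frac{dt}{ds}=B_i(t)\,g_i(s,t)+O(\eta).
\end{equation}

Fix $0<\varrho<\varrho_0$. Suppose that the true orbit reaches the level
$\Sigma_i=-\sigma\varrho$ within $O(\varrho)$ of $(b,R_i(b))$. On $I$, the
function $B_ig_i$ has Lipschitz constant $O(1/(1+s^2))$ in $t$, which is
integrable in $s$. The error term in \eqref{eq:inner} has integral $O(\varrho)$
over $|s|\leq\varrho/\eta$. Also $t_*(-\sigma\varrho/\eta)\to b$ as $\eta\to0$.
For small $\eta$, Gronwall's inequality thus gives
\[
 |t(s)-t_*(s)|=O(\varrho),\qquad |s|\leq\varrho/\eta,
\]
as long as $t(s)\in I$. If $\varrho$ is small, this estimate keeps $t(s)$ in
the interior of $I$. Hence the orbit crosses the layer and reaches the level
$\Sigma_i=\sigma\varrho$ within $O(\varrho)$ of $(b^+,R_i(b^+))$.

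Next consider the horizontal line that runs to the right from this exit point.
Along it $\sigma\Sigma_i$ increases at first, and its height differs by
$O(\varrho)$ from that of the next piece of the broken orbit. That piece meets
the curves only at its ends, transversally. For small $\varrho$, the line
therefore avoids both curves until it crosses the entry level of the next
passage, transversally and within $O(\varrho)$ of the point where that passage
begins. For fixed $\varrho$, these horizontal segments lie in a compact set
that misses the curves, and there $V_\eta\to\partial_\theta$ uniformly. So the
true orbit behaves in the same way when $\eta$ is small. The same argument
applies to the first and last pieces, which end on the line $\theta=\pi$.

Induction over the finitely many passages shows that the orbit returns as
stated, and that $\limsup|\Pi_\eta(h_\eta)-\Pi(h)|=O(\varrho)$. Now let
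$\varrho\to0$.
\end{proof}

\subsection{Prescribing the sum of the jumps}

Let $K\geq2$ be even. Let $\varphi$ be a nonzero real rational function with
\begin{equation}\label{eq:logder}
 \frac{\varphi'}{\varphi}=\frac D{AB},
\end{equation}
where $D$ is a polynomial of degree $2N$, and put $G=R'/\varphi'$. No bound on
the degree of $\varphi$ is assumed. Let $p=p_1/p_2$, where $p_1,p_2$ are real
polynomials with
\begin{equation}\label{eq:deg-p}
 \deg p_1\leq K+2N,\qquad \deg p_2\leq2N.
\end{equation}
Finally, let $\cJ\subset(0,\infty)$ be a finite union of compact intervals, and
let $\cU$ be a finite family of disjoint compact intervals in $(0,\infty)$. We
make three hypotheses.
\begin{enumerate}
\item[(1)] \emph{Isolation}: each $U\in\cU$ contains exactly one zero $z_U$ of
$AB$, and no zero of $WD$.
\item[(2)] \emph{Attraction}: $\varphi$ vanishes at every $z_U$, and this zero
is simple when $A(z_U)=0$.
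\item[(3)] \emph{Covering}: if $h\in\cJ$, then $p_2(h)\neq0$ and every real
solution of $R(t)=h$ lies in the interior of some $U\in\cU$.
\end{enumerate}
Call $U$ \emph{active} if $A(z_U)=0$, and call a real solution active if it
lies in an active interval. The function to be realized is
\begin{equation}\label{eq:S}
 S(h)=\sum_{\substack{R(b)=h\\ b\text{ active}}}G(b)-p(h),\qquad h\in\cJ.
\end{equation}

\begin{lemma}[Signs of the broken return map]\label{lem:signs}
Assume \textup{(1)--(3)}, and let $\cJ_0\subset\cJ$ be a finite set on which
$S\neq0$. There are functions $a_1,a_2,a_3$ satisfying \eqref{eq:growth} such
that all broken orbits from $\cJ$ are regular and
\[
 \sgn\bigl(\Pi(h)-h\bigr)=\sgn S(h),\qquad h\in\cJ_0.
\]
One can take $a_2$ to be a polynomial, and $a_1$ and $a_3$ to have the
denominators
\[
 D(t)^2+\kappa\qquad\text{and}\qquad p_2(-t)^2+\kappa(1+t^2)^{K/2+2N}
\]
for some $\kappa>0$.
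\end{lemma}

\begin{proof}
On an active interval $U$, the function $BR'=W/B$ has a constant sign
$\sigma_U$, and $(\varphi'B)(z_U)\neq0$. There are at most $N+1$ active
intervals. By interpolation, there is a polynomial $u$ of degree at most $N$
with
\begin{equation}\label{eq:u}
 (\varphi'Bu)(z_U)=
 \begin{cases}\sigma_U,&U\text{ active},\\ 0,&\text{otherwise}.\end{cases}
\end{equation}
The second case holds automatically, because then $B(z_U)=0$.

Put $\lambda(s)=1/(1+s^2)$. For $T>0$, define the probability measure
\[
 d\nu_T=\frac{e^{T\lambda(s)}\,ds}{I_T\,(1+s^2)^2},\qquad
 I_T=\int_\R\frac{e^{T\lambda(s)}\,ds}{(1+s^2)^2}.
\]
We first allow poles and take
\begin{equation}\label{eq:a}
 a_1=\frac{2TA}D,\qquad a_2=\frac{\mu u}{I_T},\qquad
 a_3=-\frac{\mu\,p(-t)}\pi,
\end{equation}
with a real parameter $\mu$. The layer equations of $\cC_1$ and $\cC_2$ become,
respectively,
\begin{align}
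 \frac{dt}{ds}&=-T\lambda'(s)\frac{\varphi(t)}{\varphi'(t)}
   +\frac{\mu\,B(t)u(t)}{I_T\,(1+s^2)^2},\label{eq:layer1}\\
 \frac{dt}{ds}&=\frac{\mu\,p(-t)}{\pi(1+s^2)}.\label{eq:layer2}
\end{align}

\emph{The orbits for $\mu=0$.}
On each $U\in\cU$, the vector field $-\varphi/\varphi'=-AB/D$ is smooth and
vanishes only at $z_U$. Its derivative there is $-1/k$, where $k\geq1$ is the
order of the zero of $\varphi$. So its flow $\Phi^r$, $r\geq0$, moves each point
of $U$ monotonically towards $z_U$, and $\Phi^r\to z_U$ uniformly on $U$ as
$r\to\infty$.

Let $h\in\cJ$, and let $b\in U$ satisfy $R(b)=h$. Then $b\neq z_U$. For
$\mu=0$, the passage at $(b,h)$ is $s\mapsto\Phi^{T\lambda(s)}(b)$, so $b^+=b$.
The closure of its range is the segment from $b$ to $\Phi^T(b)$, which does not
contain $z_U$. On this segment $ABWD\neq0$, and both $t$ and $R(t)$ are
positive. The graph of $R$ over it therefore misses $\cC_2$, and the passage is
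regular. The passage on $\cC_2$ at $(-h,h)$ is constant. It is regular because
$(-h,h)\notin\cC_1$ by (3), and its interval $I$ can be chosen to contain no
zero of $p_2(-t)$.

Thus for $\mu=0$ every broken orbit from $\cJ$ is regular and $\Pi(h)=h$. By
compactness, for each fixed $T$ these orbits remain regular when $|\mu|$ is
small.

\emph{The first variation.}
Along a solution of \eqref{eq:layer1},
\[
 \frac d{ds}\Bigl(e^{T\lambda(s)}\varphi(t(s))\Bigr)
 =\mu\,(\varphi'Bu)(t(s))\,\frac{e^{T\lambda(s)}}{I_T\,(1+s^2)^2}.
\]
Since $\lambda(\pm\infty)=0$, a passage with sign $\sigma$ satisfies
\[
 \varphi(b^+)-\varphi(b)=\sigma\mu\int_\R(\varphi'Bu)(t(s))\,d\nu_T(s).
\]
We have $\varphi'(b)\neq0$, because $(ABD)(b)\neq0$. So, for fixed $T$, the
height changes by
\begin{equation}\label{eq:jump}
 R(b^+)-R(b)=\mu\,\sigma\,G(b)\int_\R
 (\varphi'Bu)\bigl(\Phi^{T\lambda(s)}(b)\bigr)\,d\nu_T(s)+O(\mu^2).
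\end{equation}
Now $\lambda\leq1/2$ for $|s|\geq1$, while $\lambda\geq4/5$ for $|s|\leq1/2$.
Hence $\nu_T([-1,1])\to1$ as $T\to\infty$. For $|s|\leq1$ we have
$\Phi^{T\lambda(s)}(b)\to z_U$ uniformly. The integral in \eqref{eq:jump}
therefore tends to $(\varphi'Bu)(z_U)$. By \eqref{eq:u}, the coefficient of
$\mu$ in \eqref{eq:jump} tends to $G(b)$ if $b$ is active, and to zero
otherwise.

By \eqref{eq:layer2}, the passage on $\cC_2$ changes $t$ by
$\mu p(h)+O(\mu^2)$, and so changes the height by $-\mu p(h)+O(\mu^2)$.
Composing all the passages gives
\[
 \Pi(h)=h+\mu S_T(h)+O(\mu^2),\qquad \lim_{T\to\infty}S_T(h)=S(h).
\]
Fix $T$ so that $S_T$ and $S$ have the same signs on $\cJ_0$. Then fix $\mu>0$
so small that all broken orbits from $\cJ$ are regular and $\Pi(h)-h$ has these
signs.

\emph{Removing the poles.}
In \eqref{eq:a}, replace $A/D$ and $p(h)$ by
\[
 \frac{AD}{D^2+\kappa}\qquad\text{and}\qquad
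 \frac{p_1(h)\,p_2(h)}{p_2(h)^2+\kappa(1+h^2)^{K/2+2N}}.
\]
Both functions are bounded on $\R$, by $\deg D=2N\geq\deg A$ and
\eqref{eq:deg-p}. So \eqref{eq:growth} holds. As $\kappa\to0$, they converge in
$C^1$ to the original functions on compact intervals without zeros of $D$ and
$p_2$, respectively. Since $\cJ$ is compact, regularity and the signs on
$\cJ_0$ persist for small $\kappa$.
\end{proof}

We say that $S$ has \emph{$L$ sign changes on $\cJ$} if $\cJ$ contains $L$
intervals with disjoint interiors such that $S$ has strictly opposite signs at
the two ends of each.

\begin{theorem}[Trace realization]\label{thm:realization}
Assume \textup{(1)--(3)}, and suppose that $S$ has $L$ sign changes on $\cJ$.
Then some vector field of type $(6N+K/2+3,\,6)$ has at least $L$ essential
hyperbolic limit cycles.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:signs} to the endpoints of the $L$ intervals. By
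Lemma~\ref{lem:layers}, we can fix $\eta$ so that $\Pi_\eta$ is defined on $\cJ$
and $\Pi_\eta(h)-h$ changes sign on each of these intervals.

We next clear denominators. Put $n=6N+K/2+3$ and
\[
 \Delta=(\eta^2+\Sigma_1^2)^2(\eta^2+\Sigma_2^2)(D^2+\kappa)
 \bigl(p_2(-t)^2+\kappa(1+t^2)^{K/2+2N}\bigr).
\]
This polynomial is positive. Its degree in $h$ is $6$, and its degree in $t$ is
\[
 (4N+4)+2+4N+(K+4N)=2n.
\]
Its leading coefficient in $t$ is a positive constant, so $\Delta/(1+t^2)^n$ is
positive on all of $\cZ$. Multiply the components of $V_\eta$ in the basis
$\partial_\theta,\partial_h$ by $\Delta$. By \eqref{eq:field} and
\eqref{eq:profiles}, the results are polynomials of degree at most $6$ in $h$.
By \eqref{eq:decay}, they have degree at most $2n$ in $t$. For $0\leq j\leq2n$,
\[
 \frac{t^j}{(1+t^2)^n}=\sin^j(\theta/2)\cos^{2n-j}(\theta/2)
\]
is a trigonometric polynomial of degree at most $n$. Hence
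\[
 V=\frac{\Delta}{(1+t^2)^n}\,V_\eta=E\,\partial_\theta+F\,\partial_h
\]
has type $(n,6)$, and it has the same oriented orbits as $V_\eta$.

To obtain hyperbolicity we rotate the field, following Duff~\cite{Duf53}. The
field $V^\varepsilon=(E-\varepsilon F)\partial_\theta+(F+\varepsilon E)\partial_h$
also has type $(n,6)$. Its first return map $\Pi(h,\varepsilon)$ is defined and
analytic near $\cJ\times\{0\}$. Let $\xi$ be the derivative of the flow with
respect to $\varepsilon$ at $\varepsilon=0$, along an orbit starting on the
line $\theta=\pi$. Then $\omega=\det(V,\xi)$ satisfies
\[
 \dot\omega=(\operatorname{div}V)\,\omega+E^2+F^2,\qquad\omega(0)=0.
\]
So $\omega>0$ at the return time, and there
$\omega=E\,\partial_\varepsilon\Pi$. Thus $\partial_\varepsilon\Pi\neq0$ near
$\cJ\times\{0\}$, and the equation $\Pi(h,\varepsilon)=h$ defines a smooth
curve. By Sard's theorem, the projection of this curve to the
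$\varepsilon$-axis has arbitrarily small regular values. For such a value, all
zeros of $\Pi(h,\varepsilon)-h$ in $\cJ$ are simple, and the $L$ sign changes
persist.

We obtain $L$ distinct fixed points with positive multiplier different from
one. Each lies on an essential hyperbolic limit cycle. These cycles are
distinct, because each meets the line $\theta=\pi$ exactly once.
\end{proof}

\section{A pencil with geometrically spaced roots}\label{sec:pencil}

Let $N\geq2$ and $K=12N$, and let $q\geq2$ be a large parameter. Define
\begin{equation}\label{eq:AB}
 A(t)=t\prod_{j=1}^N\bigl(t-\tfrac34q^j\bigr),\qquad
 B(t)=\prod_{j=1}^N(t-q^j),
\end{equation}
and keep the notation $R=A/B$ and $W=A'B-AB'$. Put
\begin{equation}\label{eq:gamma-phi}
 \gamma=\frac{t^{N+1}}B,\qquad
 \varphi=R\gamma^{-K}=\frac{AB^{K-1}}{t^{K(N+1)}}.
\end{equation}
Then \eqref{eq:logder} holds with the polynomial
\[
 D=A'B+(K-1)AB'-K(N+1)\frac{A}{t}\,B.
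\]
The coefficient of $t^{2N}$ in $D$ is $1-K$, so $\deg D=2N$. At a zero of $B$
we have $D=(K-1)AB'\neq0$. Since $R'/R=W/(AB)$,
\begin{equation}\label{eq:G}
 G=\frac{R'}{\varphi'}=\frac WD\,\gamma^K.
\end{equation}

\subsection{The trace has small degree}

Define
\begin{equation}\label{eq:trace}
 p(h)=\sum_{R(t)=h}G(t),
\end{equation}
where the sum runs over the $N+1$ complex roots of $A-hB$, counted with
multiplicity.

\begin{lemma}[Degree of the trace]\label{lem:trace}
Let $p_2(h)=\prod_\xi(h-R(\xi))$, where $\xi$ runs over the $2N$ zeros of $D$
with multiplicity. Then $p_2$ and $p_1=p_2p$ are real polynomials satisfying
\eqref{eq:deg-p}.
\end{lemma}

\begin{proof}
The numbers $R(\xi)$ are finite, because $D$ and $B$ have no common zero. They
are permuted by conjugation, so $p_2$ is a real polynomial of degree $2N$. The
function $p$ is symmetric in the roots of $A-hB$, so it is a real rational
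function of $h$. Moreover,
\[
 p_1(h)=\sum_{R(t)=h}p_2(R(t))\,G(t).
\]
The function $p_2\circ R$ vanishes at each zero of $D$ to at least the same
order as $D$. By \eqref{eq:G}, the summand has poles only at poles of $R$. Hence
$p_1$ has no finite pole, and is a polynomial.

As $h\to\infty$, the roots tend to the simple poles $q,\ldots,q^N,\infty$ of
$R$. Near these points both $\gamma/R$ and $W/D$ are bounded. Each term of
\eqref{eq:trace} is therefore $O(|h|^K)$, and $\deg p_1\leq K+2N$.
\end{proof}

\subsection{The limit at each scale}

For $1\leq\ell\leq N$, put
\[
 k_\ell=N+2-\ell,\qquad c_\ell=\left(\tfrac34\right)^{N-\ell}q^\ell,\qquad
 \Gamma_\ell=(-1)^{N-\ell}q^{\ell-\binom{N-\ell+1}2},
\]
and define the polynomials
\begin{align*}
 w(\tau)&=\bigl(\tau-\tfrac12\bigr)\bigl(\tau-\tfrac32\bigr),\\
 d_\ell(\tau)&=w(\tau)-K\bigl(\tau-\tfrac34\bigr)\bigl((k_\ell-1)\tau-k_\ell\bigr).
\end{align*}
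Since $k_\ell\geq2$, the polynomial $d_\ell$ is quadratic. It satisfies
\begin{equation}\label{eq:d-values}
 d_\ell(3/4)=-3/16<0,\qquad d_\ell(1)=(K-1)/4>0,
\end{equation}
so both of its roots are real.

\begin{lemma}[Local models]\label{lem:limits}
Put $t=q^\ell\tau$. As $q\to\infty$, uniformly for $\tau$ in compact subsets of
$\C\setminus\{0\}$,
\begin{gather}
 \frac{(\tau-1)R(t)}{c_\ell}\to\tau\bigl(\tau-\tfrac34\bigr),\qquad
 \frac{(\tau-1)\gamma(t)}{\Gamma_\ell}\to\tau^{k_\ell},\label{eq:lim1}\\
 \Theta_\ell W(t)\to w(\tau),\qquad \Theta_\ell D(t)\to d_\ell(\tau).\label{eq:lim2}
\end{gather}
Here $\Theta_\ell=t(\tau-\frac34)(\tau-1)/(A(t)B(t))$, which is holomorphic and
has no zero on a given compact set once $q$ is large.
\end{lemma}

\begin{proof}
The factor $(t-\frac34q^j)/(t-q^j)$ tends to $1$ for $j<\ell$, and to $3/4$ for
$j>\ell$. The factor $t-q^j$ is asymptotic to $t$ for $j<\ell$, and to $-q^j$
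for $j>\ell$. This gives \eqref{eq:lim1}.

For \eqref{eq:lim2}, use the logarithmic derivatives
\begin{align*}
 \frac{tW}{AB}&=1+\sum_{j=1}^N\left(\frac t{t-\frac34q^j}-\frac t{t-q^j}\right),\\
 \frac{tD}{AB}&=\frac{tW}{AB}-K\left(N+1-\sum_{j=1}^N\frac t{t-q^j}\right).
\end{align*}
Each fraction with $j<\ell$ tends to $1$, and each fraction with $j>\ell$ tends
to $0$. Up to uniformly small errors, the right sides are therefore
\[
 \frac{w(\tau)}{(\tau-\frac34)(\tau-1)}\qquad\text{and}\qquad
 \frac{w(\tau)}{(\tau-\frac34)(\tau-1)}-K\left(k_\ell-\frac\tau{\tau-1}\right).
\]
Multiplying by $(\tau-\frac34)(\tau-1)$ gives \eqref{eq:lim2}.
\end{proof}

\subsection{The roots in a window}

Parametrize the $\ell$th window by
\[
 h_\ell(\vartheta)=c_\ell\bigl(\tfrac54+\cos\vartheta\bigr),\qquad
 0<\vartheta<\pi,
\]
and put $\tau(\vartheta)=1+\frac12e^{i\vartheta}$. Define
\begin{equation}\label{eq:Gl}
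 G_\ell(\tau)=\frac{w(\tau)}{d_\ell(\tau)}
 \left(\frac{\tau^{k_\ell}}{\tau-1}\right)^K.
\end{equation}
This function does not depend on $q$, and all its zeros and poles are real.

\begin{lemma}[Roots and their sizes]\label{lem:roots}
Let $h=h_\ell(\vartheta)$, with $\vartheta$ in a compact subset of $(0,\pi)$.
For large $q$, the roots of $A-hB$ consist of one real root $b_j$ for each
$j\in\{1,\ldots,N\}\setminus\{\ell\}$ and one nonreal pair $\zeta,\bar\zeta$.
As $q\to\infty$, uniformly in $\vartheta$,
\begin{equation}\label{eq:root-limits}
 \frac{b_j}{q^j}\to1\quad(j<\ell),\qquad
 \frac\zeta{q^\ell}\to\tau(\vartheta),\qquad
 \frac{b_j}{q^j}\to\frac34\quad(j>\ell),
\end{equation}
and
\begin{equation}\label{eq:G-limits}
 \Gamma_\ell^{-K}G(\zeta)\to G_\ell(\tau(\vartheta)),\qquad
 \Gamma_\ell^{-K}G(b_j)\to0\quad(j<\ell).
\end{equation}
None of these roots is a zero of $D$.
\end{lemma}

\begin{proof}
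At the scale $t=q^j\tau$, write the equation $R(t)=h$ as
\[
 \frac{(\tau-1)R(t)}{c_j}-\frac h{c_j}(\tau-1)=0.
\]
If $j>\ell$, then $h/c_j\to0$, and by \eqref{eq:lim1} the left side tends to
$\tau(\tau-\frac34)$. If $j<\ell$, then $h/c_j\to\infty$, and the left side
divided by $h/c_j$ tends to $1-\tau$. If $j=\ell$, the left side tends to
\[
 \tau^2-(2+\cos\vartheta)\tau+\tfrac54+\cos\vartheta
 =\bigl(\tau-\tau(\vartheta)\bigr)\bigl(\tau-\overline{\tau(\vartheta)}\bigr).
\]
Rouch\'e's theorem gives exactly one root near each of the limits in
\eqref{eq:root-limits}, and one near $\overline{\tau(\vartheta)}$. By
uniqueness and conjugation symmetry, the roots $b_j$ are real. We have found
$N+1$ roots, so there are no others. By \eqref{eq:d-values} and
\eqref{eq:lim2}, none of them is a zero of $D$ for large $q$, and $W/D$ stays
bounded at each of them.

The first limit in \eqref{eq:G-limits} follows from \eqref{eq:G} and
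Lemma~\ref{lem:limits}. Now let $j<\ell$. Dividing the two limits in
\eqref{eq:lim1}, at scale $j$ and near $\tau=1$, gives
$\gamma(b_j)/R(b_j)=O(|\Gamma_j|/c_j)$. Since $R(b_j)=h=O(c_\ell)$,
\[
 \frac{\gamma(b_j)}{\Gamma_\ell}
 =O\!\left(\frac{|\Gamma_j|/c_j}{|\Gamma_\ell|/c_\ell}\right)
 =O\!\left(q^{\binom{N-\ell+1}2-\binom{N-j+1}2}\right)=O(1/q).
\]
This proves the second limit.
\end{proof}

\section{Oscillation of the nonreal pair}\label{sec:oscillation}

We first count sign changes for the limit functions $G_\ell$. We then choose
one value of $q$ that works in all the windows.

\begin{lemma}[Phase count]\label{lem:phase}
For each $\ell$, there are $2Nk_\ell+1$ points
$\vartheta_{\ell,0}<\cdots<\vartheta_{\ell,2Nk_\ell}$ in $(2\pi/3,\pi)$ at which
$\re G_\ell(\tau(\vartheta))$ is nonzero and alternates in sign.
\end{lemma}

\begin{proof}
As $\vartheta$ goes from $2\pi/3$ to $\pi$, the point $\tau(\vartheta)$ moves
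through the upper half-plane from $(3+i\sqrt3)/4$ to $1/2$. Its argument goes
from $\pi/6$ to $0$, while $\arg(\tau(\vartheta)-1)=\vartheta$ increases by
$\pi/3$. A continuous argument of the $K$th power in \eqref{eq:Gl} therefore
has net decrease
\[
 K\left(\frac{k_\ell\pi}6+\frac\pi3\right)=(2Nk_\ell+4N)\pi.
\]
The quotient $w/d_\ell$ consists of four real linear factors. Its argument on
the upper half-plane stays in an interval of length $4\pi$. Since $N\geq2$, a
continuous argument of $G_\ell(\tau(\vartheta))$ decreases by more than
$(2Nk_\ell+1)\pi$ between two points of $(2\pi/3,\pi)$. It therefore passes, in
order, through $2Nk_\ell+1$ consecutive multiples of $\pi$.
\end{proof}

\begin{proposition}[Cubic number of sign changes]\label{prop:count}
Let $A,B,\varphi,p$ be as in Section~\ref{sec:pencil}. For all large $q$, there
are $\cJ$ and $\cU$ satisfying \textup{(1)--(3)} such that $S$ has $N^2(N+3)$
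sign changes on $\cJ$.
\end{proposition}

\begin{proof}
None of the polynomials $w,d_1,\ldots,d_N$ vanishes at $3/4$ or at $1$. Choose
$0<\epsilon_0<1/8$ so that they have no zero within distance $\epsilon_0$ of
these two points. Let $\cU$ consist of the $2N$ intervals
\[
 q^j\bigl[\tfrac34-\epsilon_0,\tfrac34+\epsilon_0\bigr],\qquad
 q^j[1-\epsilon_0,1+\epsilon_0],\qquad1\leq j\leq N,
\]
and let
\[
 \cJ=\bigcup_{\ell=1}^N
 h_\ell\bigl([\vartheta_{\ell,0},\vartheta_{\ell,2Nk_\ell}]\bigr).
\]
For large $q$, the intervals in $\cU$ are disjoint, and so are the $N$
intervals that make up $\cJ$.

Hypothesis (1) follows from \eqref{eq:AB} and \eqref{eq:lim2}. Hypothesis (2)
follows from \eqref{eq:gamma-phi}. By Lemma~\ref{lem:roots}, for $h\in\cJ$ the
real roots of $A-hB$ lie in the interiors of the intervals in $\cU$. No root is
a zero of $D$, so $p_2(h)\neq0$. This is hypothesis (3).

In the $\ell$th window, the active roots are the $b_j$ with $j>\ell$. By
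\eqref{eq:S} and \eqref{eq:trace},
\[
 S(h)=-2\re G(\zeta)-\sum_{j<\ell}G(b_j).
\]
Hence \eqref{eq:G-limits} gives
\[
 \Gamma_\ell^{-K}S(h_\ell(\vartheta))\longrightarrow
 -2\re G_\ell(\tau(\vartheta))\qquad(q\to\infty).
\]
Lemma~\ref{lem:phase} involves finitely many points, and $h_\ell$ is monotone.
So for large $q$, the function $S$ has $2Nk_\ell$ sign changes in the $\ell$th
window, for all $\ell$ simultaneously. Their total number is
\[
 2N\sum_{k=2}^{N+1}k=N^2(N+3).\qedhere
\]
\end{proof}

\section{From the cylinder to the plane}\label{sec:shear}

Near the graph $y=x^m$, a power $x^{im+j}$ can be replaced by $y^ix^j$.
Lundberg~\cite[Lemma~6 and Section~3]{Lun26} used this substitution to
transplant a Melnikov integral. We need a version for arbitrary vector fields
on $\cZ$, and we include the proof.

\begin{lemma}[Shearing]\label{lem:shear}
Suppose that a vector field of type $(n,e)$ has $L$ essential hyperbolic limit
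cycles. For every integer $m\geq2$, some planar polynomial vector field of
degree at most
\[
 \lfloor n/m\rfloor+(2e+4)m-2
\]
has $L$ nested hyperbolic limit cycles.
\end{lemma}

\begin{proof}
Let the given field be $E\,\partial_\theta+F\,\partial_h$. For $\delta>0$,
define the polynomials
\[
 v=\frac{y-x^m}\delta,\qquad \hat h=\frac{x^2+v^2-1}\delta,
\]
which have degrees $m$ and $2m$. Write
$E=E_0(\cos\theta,h)+\sin\theta\,E_1(\cos\theta,h)$, where $E_0,E_1$ are
polynomials of degree at most $n$ in the first variable and at most $e$ in the
second. Form a polynomial $E^\sharp(x,y)$ by the replacements
\[
 (\cos\theta)^{im+j}\mapsto y^ix^j\quad(0\leq j<m),\qquad
 \sin\theta\mapsto v,\qquad h\mapsto\hat h.
\]
Form $F^\sharp$ from $F$ in the same way. Both have degree at most
$\lfloor n/m\rfloor+2m-1+2me$. Put
\[
 X_1=-vE^\sharp+\tfrac\delta2\,xF^\sharp,\qquad
 X_2=xE^\sharp+\tfrac\delta2\,vF^\sharp,
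\]
and consider the polynomial system
\begin{equation}\label{eq:planar}
 \dot x=X_1,\qquad\dot y=mx^{m-1}X_1+\delta X_2.
\end{equation}
Its degree is at most $\lfloor n/m\rfloor+(2e+4)m-2$, and it gives
$\dot v=X_2$.

Introduce coordinates $(\theta,h)$ on the punctured plane by
\[
 x=r\cos\theta,\qquad v=r\sin\theta,\qquad r=\sqrt{1+\delta h}.
\]
Then $\hat h=h$ and $y=x^m+\delta v$, and \eqref{eq:planar} becomes
\[
 \dot\theta=E^\sharp,\qquad\dot h=r^2F^\sharp.
\]
As $\delta\to0$, this field tends to $E\,\partial_\theta+F\,\partial_h$ in $C^1$
on compact subsets of $\cZ$. Hyperbolic limit cycles persist under $C^1$-small
perturbations. For small $\delta$, the system \eqref{eq:planar} therefore has
$L$ hyperbolic limit cycles. They are disjoint simple closed curves that
surround the origin, so they are nested.
\end{proof}

\section{Proof of the main theorem}\label{sec:main-proof}

Fix $m\geq2$, and put $N=m^2$ and $K=12N$. The remaining parameters are fixed
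one at a time, in the order
\[
 \{\vartheta_{\ell,i}\}\longrightarrow q\longrightarrow T\longrightarrow\mu
 \longrightarrow\kappa\longrightarrow\eta\longrightarrow\varepsilon
 \longrightarrow\delta.
\]
None of them affects the degree bounds.

\subsection{Limit cycles on the cylinder}

Choose $q$, $\cJ$, and $\cU$ as in Proposition~\ref{prop:count}. The polynomial
$D$ has degree $2N$, and Lemma~\ref{lem:trace} supplies \eqref{eq:deg-p}. So
Theorem~\ref{thm:realization} applies with $L=N^2(N+3)$. Since
$6N+K/2+3=12N+3$, it gives a vector field of type $(12N+3,\,6)$ with at least
\[
 N^2(N+3)=m^6+3m^4
\]
essential hyperbolic limit cycles.

\subsection{The degree in the plane}

Apply Lemma~\ref{lem:shear} with $n=12m^2+3$ and $e=6$. Since $m\geq2$, the
resulting planar field has degree at most
\[
 \left\lfloor\frac{12m^2+3}m\right\rfloor+16m-2\leq28m-1.
\]
It has at least $m^6+3m^4$ nested hyperbolic limit cycles. This proves
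Theorem~\ref{thm:main}.

\paragraph{A numerical comparison.}
For $m=10$, inequality \eqref{eq:main} gives $H(280)\geq1\,030\,000$. In the
same degree, the bound of~\cite{Lun26} is
$\lfloor280/12\rfloor^4=279\,841$.

\subsection{Proof of Corollary~\ref{cor:all-degrees}}

Let $d\geq56$ and put $m=\lfloor d/28\rfloor$. Then $m\geq2$ and $28m\leq d$.
By \eqref{eq:def-H} and \eqref{eq:main},
\[
 H(d)\geq H(28m)\geq m^6=\left\lfloor\frac d{28}\right\rfloor^6.
\]

\section*{Remark}

This paper does not settle Smale's question. Corollary~\ref{cor:all-degrees}
shows that any power bound for $H(d)$ must have exponent at least six. We have
neither proved such a bound nor obtained superpolynomial growth, and we do not
claim that six is the true exponent. A natural attempt to go further is to
realize the trace $p$ itself by a second trace identity. However, placing one
layer inside another multiplies the numbers of crossings. In our construction
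the degree in $t$ grows at least linearly with the number of crossings, and we
have not found a way to iterate at lower cost.

\end{document}
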